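\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
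\newcommand{\cZ}{\mathcal Z}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gP}{\mathfrak P}
\newcommand{\rH}{\mathrm H}
\newcommand{\rY}{\mathrm Y}
\newcommand{\tF}{\mathtt F}
\newcommand{\tV}{\mathtt V}
\newcommand{\bV}{\mathbf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}

\title[Level raising for theta functions and Asai motives]{Arithmetic level raising for theta functions and\\ Selmer groups of Asai motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
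Let $F/F_0$ be a quadratic extension of totally real fields and $M$ a CM quadratic extension of $F_0$. Let $\pi$ be an automorphic representation of trivial weight of a definite unitary group in $n\geq 2$ variables over $F$, with cuspidal base change to $MF$. We prove that if a twisted Fourier--Jacobi period of $\pi$ is nonzero, then the Bloch--Kato Selmer group of the associated twisted Asai representation vanishes. We assume a condition on the $\ell$-adic image, but nothing about the residual representation or the reduction at $\ell$. Together with the twisted Gan--Gross--Prasad conjecture, this gives the Beilinson--Bloch--Kato conjecture in analytic rank zero for these motives of rank $n^2$. The proof combines an arithmetic level raising theorem for theta functions with a reciprocity law on the supersingular locus of the Shimura variety for $U(1,n-1)\times U(n-1,1)$.
\end{abstract}

\maketitle
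\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The supersingular locus of a Shimura variety mod $p$ is built from a Shimura set, so it turns functions on a finite set into \'etale cohomology classes. Arithmetic level raising theorems say that enough classes arise in this way. The first one is due to Ribet \cite{Rib} and rests on Ihara's lemma \cite{Iha}. Since the work of Bertolini and Darmon \cite{BD}, the main purpose of such theorems has been to bound Selmer groups.

For the group $U(1,n-1)\times U(n-1,1)$ over a real quadratic field, Helm, Tian and Xiao \cite{HTX} showed that the supersingular components at an inert prime generically span the Tate classes. Following Zhou \cite{Zhou}, Tao \cite{Tao} computed a higher Chow group of this supersingular locus and studied its level raising map for $n\leq 3$. The sequel \cite{Seq} continues that study using Yang's Ihara lemma \cite{Yang}. The middle cohomology of these varieties realizes Asai representations. For $n=2$, Liu \cite{Liu16} used the supersingular curves to bound twisted triple product Selmer groups. In arbitrary rank, Selmer groups at the central point have been bounded for Rankin--Selberg motives by Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ}, and in the Friedberg--Jacquet setting by Corato-Zanarella \cite{CZ}. Both works raise the level of the cusp form and restrict the coefficient prime to be admissible. For Asai motives, the relevant period was introduced by Gan, Gross and Prasad \cite{GGP} and its arithmetic analogue by Z.~Zhang \cite{ZhZ}. We know of no earlier result bounding Selmer groups by this period when $n\geq3$.

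In this paper we obtain such a result for every $n$. The new point is that we raise the level of a theta function and leave the cusp form alone.

Here are the precise statements. Let $F/F_0$ be a quadratic extension of totally real fields and $M/F_0$ a CM quadratic extension. Put $E=MF$, let $\tau$ generate $\Gal(E/M)$, and let $E_0$ be the third quadratic extension of $F_0$ in $E$. The case $F_0=\QQ$ is allowed. Let $V$ be a totally positive definite hermitian space over $M$ of dimension $n\geq2$, and put
\[
H=U(V)\subseteq G=\mathrm{Res}_{F/F_0}U(V\otimes_{F_0}F).
\]
Write $\AAA$ for the adeles of $F_0$. Let $\pi$ be an automorphic representation of $G(\AAA)$ with trivial archimedean component whose base change $\Pi$ to $\GL_n(\AAA_E)$ is cuspidal.

Let $\mu$ be an automorphic character of $\AAA_M^\times$ that restricts to the quadratic character of $M/F_0$ on $\AAA^\times$ and has archimedean components $(z/|z|)^{\pm1}$. Together with a totally imaginary $e\in M^\times$, it defines a Weil representation $\omega$ of $H(\AAA)$. We choose the signs of $e$ so that the Gaussian is fixed by $H(F_0\otimes\mathbb R)$.

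\begin{definition}
A \emph{theta function} is a theta series for $\omega$ whose archimedean Schwartz function is the Gaussian. For $\phi\in\pi$ and a theta function $\theta$, the \emph{twisted Fourier--Jacobi period} is
\[
\cP(\phi,\theta)=\int_{H(F_0)\backslash H(\AAA)}\phi(h)\theta(h)\,dh .
\]
\end{definition}

Let $L\subseteq\mathbb C$ be a sufficiently large number field and $\lambda\mid\ell$ a prime of $L$. Let $\rho:\Gamma_E\to\GL_n(L_\lambda)$ and $\rho_\mu:\Gamma_M\to L_\lambda^\times$ be attached to $\Pi|\det|^{(1-n)/2}$ and $\mu|\cdot|^{-1/2}$. Write $\As(\rho)$ for the tensor induction of $\rho$ to $\Gamma_M$, and put
\[
\bV=\As(\rho)\otimes\rho_\mu(n).
\]
This representation has weight $-1$, and $L(0,\bV)=L(\frac12,\As(\Pi)\otimes\mu)$.

\begin{hypothesis}\label{hyp}
\begin{enumerate}
\item The representation $\rho\otimes\rho^\tau$ is absolutely irreducible on every open subgroup of $\Gamma_E$.
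\item There is $\sigma\in\Gamma_{E_0}\setminus\Gamma_E$ on which the $\ell$-adic cyclotomic character is $-1$ and such that $\rho(\sigma^2)$ has distinct eigenvalues.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{main}
Suppose that $\cP(\phi,\theta)\neq0$ for some $\phi\in\pi$ and some theta function $\theta$. Under Hypothesis~\ref{hyp}, we have $\rH^1_f(M,\bV)=0$.
\end{theorem}

The prime $\ell$ may be $2$ or divide the level, and $\rho$ may be residually reducible. The condition on $\ell$ in the next statement excludes only finitely many primes, which depend only on the fields.

\begin{corollary}\label{cor1}
Suppose that $\cP\neq0$ on $\pi$ and that one of the following holds.
\begin{enumerate}
\item For some finite place $w$ of $E$, $\Pi_w$ is a twist of the Steinberg representation and $\Pi_{\tau w}$ is unramified.
\item $\Pi$ corresponds to $\mathrm{Sym}^{n-1}$ of a non-CM elliptic curve over $F$ that is not geometrically isogenous to its conjugate over $F_0$.
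\end{enumerate}
Then $\rH^1_f(M,\bV)=0$ for every $\lambda$ such that $E\not\subseteq M(\zeta_{\ell^\infty})$.
\end{corollary}

The twisted Gan--Gross--Prasad conjecture \cite{GGP} predicts that if $L(\frac12,\As(\Pi)\otimes\mu)\neq0$, then the period is nonzero on some descent of $\Pi$, for some skew-hermitian space over $M$.

\begin{corollary}\label{cor2}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\AAA_E)$ with the infinitesimal character of the trivial representation. Assume this prediction for $(\Pi,\mu)$, and assume Hypothesis~\ref{hyp}. If $L(\frac12,\As(\Pi)\otimes\mu)\neq0$, then $\rH^1_f(M,\bV)=0$.
\end{corollary}

Corollary~\ref{cor2} is conditional, and we do not prove the prediction. Lu, Wang and Zhang \cite{LWZ} prove it under local assumptions, but their assumption at infinity excludes CM extensions. All results about $\pi$ also use the endoscopic classification for unitary groups \cite{Mok,KMSW}, for a cuspidal parameter, and share whatever conditions that work depends on.

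We turn to the two geometric theorems behind Theorem~\ref{main}. Let $\gp\mid p$ be a degree one prime of $F_0$ that is inert in $F$ and split in $E_0$. Changing $V$ at $\gp$ and at one real place gives a Shimura variety $Z$ of dimension $n-1$, with semistable reduction at $\gp$. Among the components of its special fiber are projective spaces $\PP_z$, called balloons, indexed by the Shimura set $\Sh_H$ of $H$. Let $A$ be a CM abelian variety over $M$ attached to $\mu$. In Section~\ref{S:ALR} we define a subgroup $\cU_\gp\subseteq\rH^1(Z,A[\lambda^\infty])$ and prove the following.

\begin{theorem}[Arithmetic level raising]\label{alr}
Let $\theta$ be a theta function with values in $\cO_L$. Take the level sufficiently small and $L$ sufficiently large. For every $N$ there is $N'$ with the following property. If $\ell^{N'}\mid p+1$ and $a\in A[\lambda^N](-1)$, then some $u\in\cU_\gp$ has residue $\theta(z)a$ along $\PP_z$ for every $z\in\Sh_H$.
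\end{theorem}

These classes are Kolyvagin derivatives of Albanese maps on a cyclic cover of $Z$. Liu's description of the Albanese variety \cite{Liu21} shows that there are many of them. To see that their residues are large, we bound the abelian covers of the integral model of $Z$ independently of $\gp$. As in Ihara's work, this comes down to the supersingular locus and the congruence subgroup property.

The variety $Z$ maps to a Shimura variety $X$ of dimension $2n-2$ that is independent of $\gp$. It has good reduction at $\gp$, of the kind studied in \cite{HTX,Tao}. For $n=2$ this is the configuration of \cite{Liu16}. There are $n$ natural correspondences from $Z$ to $X$, modeled on the $n$ degeneracy maps in Tao's Ihara lemma. They turn $u$ into Galois cohomology classes $\kappa_1(u),\dots,\kappa_n(u)$.

\begin{theorem}[Reciprocity law]\label{rec}
Let $y_1,\dots,y_n$ be the Tate classes defined by the $n$ families of supersingular components of $X$ mod $\gp$. For $u\in\cU_\gp$, the singular part of $\kappa_j(u)$ at $\gp$ is, up to sign and a power of $p$,
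\[
y_j\otimes\sum_{z\in\Sh_H}\phi(z)\res_{\PP_z}(u).
\]
\end{theorem}

Section~\ref{S:Sh} introduces $X$ and $Z$ and describes the cohomology of $X$. Section~\ref{S:geom} studies the special fiber of $Z$. Theorems~\ref{alr} and~\ref{rec} are proved in Sections~\ref{S:ALR} and~\ref{S:rec}. Section~\ref{S:ell} treats the places above $\ell$, and Section~\ref{S:Sel} proves Theorem~\ref{main} and its corollaries.

\subsection*{Notation and Conventions}
\begin{itemize}
\item $\Gamma_B$ is the absolute Galois group of a field $B$. Cohomology is \'etale unless marked otherwise, and a bar denotes the geometric generic fiber. We put $k=\overline\FF_p$ and $W=W(k)$.
\item \emph{Bounded} means bounded independently of $\gp$.
\item Canonical models are normalized so that the congruence relation on the $\pi$-part of cohomology involves $\Pi$ rather than $\Pi^\vee$. The opposite choice conjugates every Galois representation by complex conjugation and does not affect Theorem~\ref{main}.
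\item Let $\cT$ be normal, flat and of finite type over a strictly henselian discrete valuation ring in which $\ell$ is invertible. Let $P$ be an $\ell$-primary abelian group. A class $u\in\rH^1(\cT_\eta,P)$ has a residue $\res_D(u)\in P(-1)$ along each component $D$ of the special fiber. If $\cT$ is regular, $u$ extends to $\cT$ exactly when all residues vanish. If $\cT_\eta$ is smooth and $f$ is a proper map from $\cT$ to a smooth scheme, then the boundary of $f_*u$ in the cohomology of the special fiber is
\begin{equation}\label{boundary}
\partial(f_*u)=\sum_D\res_D(u)\cl(f_*[D]).
\end{equation}
Indeed, localization sequences in Borel--Moore homology commute with proper pushforward.
\end{itemize}

\section{Unitary Shimura Varieties}\label{S:Sh}

\subsection{Shimura data}
Fix sufficiently small factorizable open compact subgroups $K\subseteq H(\AAA^\infty)$ and $K_G\subseteq G(\AAA^\infty)$ with $K\subseteq K_G$, fixing $\theta$ and $\phi$ respectively. Let $\Sh_H\to\Sh_G$ be the corresponding Shimura sets. Fix a finite set $S$ of rational primes containing $\ell$ and all primes at most $n+4$, outside which all our data are unramified. We shall enlarge $S$ finitely many times.

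\begin{definition}
A prime $\gp$ of $F_0$ is \emph{good} if it has degree one over a prime $p\notin S$, is inert in $F$, and splits in $E_0$.
\end{definition}

A good prime is inert in $M$. The prime of $F$ above it splits in $E$ as $\gP\bar\gP$, and $E_\gP=M_\gp=\QQ_{p^2}$.

Fix an embedding $M\subseteq\mathbb C$. Let $V'$ be the hermitian space that has signature $(n-1,1)$ at the corresponding real place, is nonsplit at $\gp$, and agrees with $V$ elsewhere. Choose a lattice $\Lambda'\subseteq V'_\gp$ of colength one in its dual. Let $Z/M$ be the Shimura variety of $U(V')$ whose level is $K^\gp$ times the stabilizer of $\Lambda'$. The action of this stabilizer on $\Lambda'^\vee/\Lambda'$ defines a cyclic \'etale cover
\[
\widetilde Z\to Z\quad\text{with group}\quad\Delta=U(\Lambda'^\vee/\Lambda'),\qquad|\Delta|=p+1 .
\]
The geometric components of $Z$ and of $\widetilde Z$ are indexed by the same finite set, which does not depend on $\gp$.

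The space $V'\otimes F$ agrees with $V\otimes F$ at every finite place, so its isomorphism class is independent of $\gp$. Let $X/M$ be its Shimura variety of level $K_G$. The varieties $X$ and $Z$ are proper if $F_0\neq\QQ$.

\subsection{Integral models}
We use the PEL moduli problems of \cite{RSZ} and \cite[\S5.2]{LTXZZ}, which involve a fixed auxiliary CM abelian variety $\cA_0$. They give models $\cX$ and $\cZ$ of $X$ and $Z$ over $W$.

The scheme $\cX$ is smooth and parametrizes polarized abelian schemes with $\cO_E$-action and level structure. Their deformations are those of the $\gP$-divisible group, which is a $p$-divisible $\ZZ_{p^2}$-module of height $2n$ and signature $(1,n-1)$. Its covariant Dieudonn\'e module has the form $D=D_1\oplus D_2$, and the spaces
\[
\omega_1=\tV D_2/pD_1,\qquad\Lie_2=D_2/\tV D_1
\]
are lines.

The scheme $\cZ$ parametrizes polarized abelian schemes $\cA$ with $\cO_M$-action and level structure. The group $\cG=\cA[\gp^\infty]$ is again of height $2n$ and signature $(1,n-1)$, and the polarization $\nu:\cG\to\cG^\vee$ has kernel of order $p^2$. On the generic fiber, $\widetilde Z$ is the torsor of isometries $\cA_0[\gp]\to\ker\nu$. By \cite[Theorems 5.2.5 and 5.3.4]{LTXZZ}, $\cZ$ is strictly semistable. Its special fiber is the union of a smooth \emph{ground stratum} and disjoint \emph{balloons} $\PP_z\simeq\PP^{n-1}$, for $z\in\Sh_H$. Each balloon meets the ground stratum in a Fermat hypersurface of degree $p+1$.

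Nearby cycles on $\cX$ and $\cZ$ compute the cohomology of the generic fibers, also when $F_0=\QQ$ \cite{LS}.

\begin{definition}
For $1\leq j\leq n$, let $q_j:\cZ_j\to\cZ$ classify factorizations
\[
\cG^\vee\to\cG''\to\cG
\]
of $p\nu^{-1}$ by $\ZZ_{p^2}$-linear isogenies, where the first has degree $p^{2j-2}$ and $\cG''$ has signature $(1,n-1)$. Let $\iota_j:\cZ_j\to\cX$ send such a point to the abelian scheme isogenous to $\cA\otimes_{\cO_M}\cO_E$ whose $\gP$-divisible group is $\cG''$ and whose $\bar\gP$-divisible group is dual to $\cG''$.
\end{definition}

The maps $q_j$ and $\iota_j$ are proper, $\cZ_1=\cZ$, and $\iota_1$ is finite. Their generic fibers descend to finite maps $Z\leftarrow Z_j\to X$ over $M$. Here $Z_j\to Z$ is the \'etale cover classifying lattices $\Lambda'^\vee\subseteq\Lambda''\subseteq p^{-1}\Lambda'$ with $\Lambda''/\Lambda'^\vee$ of length $j-1$.

\subsection{Cycles on $\cX_k$}\label{ss:cycles}
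By Rapoport--Zink uniformization \cite{RZ}, a point $w\in\Sh_G$ determines a Dieudonn\'e module $B=B_1\oplus B_2$ with $\tF B_1=\tV B_1=B_2$. Put $\bar B_i=p^{-1}B_i/B_i$. The cycle $\rY_{j,w}$ of \cite[\S4]{HTX} parametrizes the Dieudonn\'e modules between $B$ and $p^{-1}B$ given by subspaces
\begin{equation}\label{Yj}
U_1\subseteq\bar B_1,\quad U_2\subseteq\bar B_2,\qquad\dim U_1=j-1,\quad\dim U_2=j,\quad\tF U_1+\tV U_1\subseteq U_2 .
\end{equation}
It is smooth, projective and irreducible of dimension $n-1$. For a function $f$ on $\Sh_G$, put $\cl_j(f)=\sum_wf(w)[\rY_{j,w}]$. This commutes with the Hecke operators away from $p$.

The intersection pairing between $\cl_i$ and $\cl_j$ is given by a spherical Hecke operator of $\GL_n(E_\gP)$. On a representation with Satake parameters $\alpha_1,\dots,\alpha_n$, the resulting $n\times n$ matrix has determinant
\begin{equation}\label{det}
\prod_{i<j}(\alpha_i-\alpha_j)^2\Big/\prod_i\alpha_i^{n-1},
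\end{equation}
up to sign and a power of $p$ \cite[\S6 and proof of Theorem 4.18]{HTX}. The global data in \cite{HTX} differ from ours. However, these intersection numbers are computed in the Rapoport--Zink space, which is the same.

\subsection{$\ell$-adic cohomology}
We apply the multiplicity formula \cite{Mok,KMSW} to the cuspidal parameter $\Pi$. When $X$ is not proper, we also use Franke's theorem \cite{Fra} and the Jacquet--Shalika classification to exclude Eisenstein contributions. It follows that the $\pi$-parts of $\rH_c^*(\overline X,L_\lambda(n-1))$ and $\rH^*(\overline X,L_\lambda(n-1))$ agree and lie in degree $2n-2$. They have the form $\pi^{K_G}\otimes\sW$. Each of the $n^2$ discrete series at infinity contributes once, so $\dim\sW=n^2$ and the extreme Hodge types occur. The $\pi^\vee$-part is $(\pi^\vee)^{K_G}\otimes\sW^\vee$.

The following argument is of the kind used by Nekov\'a\v r \cite{Nek}.

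\begin{proposition}\label{galois}
Under Hypothesis~\ref{hyp}(1), we have $\sW\simeq\As(\rho)(n-1)$.
\end{proposition}

\begin{proof}
Put $R=\As(\rho)(n-1)$ and extend scalars to an algebraically closed field. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma_M$ on $\sW^{\rm ss}\oplus R$. The Eichler--Shimura relation \cite{DvHKZ} says that almost every Frobenius element, acting on $\sW$, is annihilated by its characteristic polynomial on $R$. Hence for all $g\in\mathbf G$, every eigenvalue of $g$ on $\sW^{\rm ss}$ is an eigenvalue on $R$.

Choose a maximal torus of $\mathbf G^\circ$ containing a Hodge--Tate cocharacter. Its weights on $\sW^{\rm ss}$ are among its weights on $R$. The two representations have the same least Hodge--Tate number, and exactly one weight of $R$ attains it. This weight therefore occurs in an irreducible $\mathbf G^\circ$-constituent of $\sW^{\rm ss}$, and it is extremal both there and in $R$. So that constituent is isomorphic to $R$. Comparing dimensions gives $\sW\simeq R\otimes\chi$ for a character $\chi$ of $\mathbf G/\mathbf G^\circ$.

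Every component of $\mathbf G$ contains an element $g$ normalizing a fixed Borel pair. Let $a$ be its eigenvalue on the highest weight line of $R$, and let $\gamma$ be the sum of the positive coroots. Then $g$ commutes with $\gamma(t)$. Exactly one eigenvalue of $g\gamma(t)$ on $R$ has maximal degree in $t$, say $at^m$. Since $\chi(g)at^m$ must also be an eigenvalue on $R$ for every $t$, we get $\chi(g)=1$.
\end{proof}

From now on $\phi$ is nonzero and has values in $\cO_L$. Projecting to the $\pi^\vee$-part and contracting with $\phi$ gives a morphism
\[
\pr:R\Gamma(\overline X,\cO_\lambda(n-1))\to T[2-2n]
\]
for some Galois stable lattice $T\subseteq\sW^\vee$. After enlarging $S$, it is a morphism of lisse complexes over $\cO_M[1/S]$.

We also enlarge $S$ so that operators supported in $S$ generate the Hecke algebra acting on the functions on $\Sh_G$ and on the cohomology of $\overline X$. Fix a place of $\overline M$ above a good prime $\gp$. By Schur's lemma and multiplicity one for $G$, there are $y_j\in\sW^\vee$ and $y_j^*\in\sW$ such that
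\[
\cl_j(f)=f\otimes y_j\quad(f\in(\pi^\vee)^{K_G}),\qquad\cl_j(f)=f\otimes y_j^*\quad(f\in\pi^{K_G}).
\]
Evaluating on fixed integral functions shows that $y_j$ and $y_j^*$ lie in lattices independent of $\gp$. We may assume $y_j\in T$. Then
\begin{equation}\label{pry}
\pr[\rY_{j,w}]=\phi(w)\,y_j .
\end{equation}
Up to an $\ell$-adic unit, $\det\langle y_i,y_j^*\rangle$ is \eqref{det} evaluated at the eigenvalues of $\rho(\Frob_\gP)$.

\section{Geometry of $\cZ_k$}\label{S:geom}

Let $\cN$ be the reduced Rapoport--Zink space for $\cZ$, so that the supersingular locus is
\begin{equation}\label{unif}
\cZ_k^{\rm ss}=H(F_0)\backslash\cN\times H(\AAA^{\infty,\gp})/K^\gp .
\end{equation}
In this section we describe varieties up to universal homeomorphism.

The degree one part of the supersingular isocrystal is $V\otimes_MW[1/p]$, with Frobenius $\varsigma=\tV^{-1}\tF$. For a lattice $C$ in it, put $C^\sharp=(\tF C)^\vee$ and $C^\flat=(\tV C)^\vee$. These operations reverse inclusions and are inverse to each other, and $C^{\sharp\sharp}=\varsigma C$. On lattices coming from $V_\gp$, both are hermitian duality.

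A point of $\cN$ is a Dieudonn\'e module $D$ that has colength one in $D^\vee$ in each degree. Taking $C=D_1$ and $C'=(D^\vee)_1$ gives
\[
\cN(k)=\{(C,C'):C\text{ has colength one in each of }C',\ C'^\sharp,\ C'^\flat\}.
\]
A \emph{vertex lattice} is a lattice $\Lambda\subseteq V_\gp$ with $p\Lambda^\sharp\subseteq\Lambda\subseteq\Lambda^\sharp$. Its type is the even integer $\dim\Lambda^\sharp/\Lambda$. Chains of vertex lattices are the simplices of the building of $SU(V_\gp)$. Define $\cN_\Lambda\subseteq\cN$ by the condition $C'=\Lambda\otimes W$ if $\Lambda$ has type $0$, and by $\Lambda\subseteq C$ otherwise. Those of type $0$ are the balloons.

By Cho \cite[Theorem 1.1]{Cho}, the $\cN_\Lambda$ are projective and irreducible and form a locally finite cover of $\cN$. Their intersections are read off from the definition.
\begin{itemize}
\item If $\Lambda$ and $\Lambda_1$ have positive type, then $\cN_\Lambda\cap\cN_{\Lambda_1}$ is empty or equal to $\cN_{\Lambda+\Lambda_1}$.
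\item If $\Lambda$ has positive type and $\Lambda_0$ has type $0$, then $\cN_\Lambda\cap\cN_{\Lambda_0}$ is a projective space when $\Lambda\subseteq\Lambda_0$, and is empty otherwise.
\end{itemize}

\begin{proposition}\label{simply}
If $n\geq4$, then $\cN$ is connected and every $\ZZ/\ell^N$-torsor on $\cN$ is trivial.
\end{proposition}

\begin{proof}
We use the following observation twice. Suppose a torsor is trivial on each $\cN_\Lambda$ whose type lies in a given set. Along any chain of vertex lattices, the intersection of the $\cN_\Lambda$ is nonempty and connected. So the sets of sections form a local system on the subcomplex of the building spanned by those types. If the subcomplex is simply connected, we can choose compatible sections. By the description of the intersections, they glue over the union.

If $\Lambda$ has type $0$ or $2$, then $\cN_\Lambda$ is a projective space. Suppose the type is $4$. Since $C\subseteq C'^\sharp\subseteq C^\sharp$, the line $C/\Lambda$ lies on the Fermat surface in $\PP(\Lambda^\sharp/\Lambda)$. If $C\neq\varsigma C$, there is exactly one choice of $C'$, given by $C'^\sharp=C+\varsigma C$. If $C=\varsigma C$, the choices form a $\PP^1$. A smooth surface in $\PP^3$ is simply connected, so torsors on $\cN_\Lambda$ are trivial.

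The subcomplex spanned by the types $0,2,4$ is a type-selected subcomplex of a building. It is shellable of dimension two \cite{Bj}, hence simply connected. Thus any torsor on $\cN$ is trivial on the union $\cN_{\leq4}$ of the corresponding $\cN_\Lambda$.

Now let $\Lambda$ have type $2m\geq6$. Then $\cN_\Lambda$ is a variety of flags of type $(m-1,m)$ in $(\Lambda^\sharp/\Lambda)\otimes k$, defined by a condition on the relative position of a flag and its Frobenius image. It is therefore stratified by fine Deligne--Lusztig varieties. Each of these has a finite \'etale cover by a classical Deligne--Lusztig variety $X(w)$ \cite{He}. As $p$ exceeds the Coxeter number, all strata are smooth and affine \cite[Theorem 9.7]{DL}. Those of dimension at least two have $\rH^1_c=0$. Hence $\rH^1(\cN_\Lambda)$ injects into $\rH^1$ of the union of the strata of dimension at most one.

A point of this union lifts to a full flag that differs from its Frobenius image in at most one step. One of the steps of dimension $m-1$ or $m-2$ is then rational. So $C$ contains a vertex lattice of type $2$ or $4$, and the point lies in $\cN_{\leq4}$. Our torsor is therefore trivial on every $\cN_\Lambda$. The observation, applied to the contractible building, finishes the proof.
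\end{proof}

\begin{theorem}\label{bounded}
If $n\geq4$, the groups $\rH^1(\cZ,\QQ_\ell/\ZZ_\ell)$ and $\rH^1(Z_{W[1/p]},\FF_\ell)$ have bounded order.
\end{theorem}

\begin{proof}
Put $P=\ZZ/\ell^N$. We first show that $\rH^i(\cZ_k,P)\to\rH^i(\cZ_k^{\rm ss},P)$ is injective for $i\leq1$.

The local Shimura datum of $\cZ$ is fully Hodge--Newton decomposable. So each non-basic Newton stratum is a finite disjoint union of central leaves \cite{GHN}, and is smooth of dimension $n-r\geq2$ for some $r\leq n/2$. Let $f:\cZ_k\to\cX_k^{\min}$ be the quasi-finite map to the minimal compactification induced by $\iota_1$. The boundary of $\cX_k^{\min}$ lies in the $\mu$-ordinary locus. That locus is affine \cite{GK}, and so are the central leaves of $\cX_k$ outside it; see \cite[Theorem 3.3.2]{CS} and \cite[\S9]{ZhM}.

A leaf of $\cZ_k$ is finite over a leaf of $\cX_k$. Hence the Newton strata of $\cZ_k$ that are neither basic nor $\mu$-ordinary are affine, and have $\rH_c^i=0$ for $i\leq1$. Over the $\mu$-ordinary locus, $Rf_*P[n-1]$ lies in nonnegative perverse degrees. Artin vanishing shows that $Rf_*P$ has no compactly supported cohomology there in degrees below $n-1$. The injectivity follows by excision.

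By \eqref{unif}, $\cZ_k^{\rm ss}$ is a disjoint union of at most $|\Sh_H|$ quotients $\Gamma\backslash\cN$, where $\Gamma=H(F_0)\cap gK^\gp g^{-1}$. Since $K$ is neat, $\Gamma$ acts freely. Its determinants are roots of unity, so $\Gamma\subseteq SU(V)$. Proposition~\ref{simply} gives $\rH^1(\Gamma\backslash\cN,P)=\Hom(\Gamma,P)$.

The group $SU(V)$ has rank at least two at $\gp$. For hermitian forms in at least four variables, the congruence kernel is then central \cite[Theorem 9.24]{PlR}, and it has order at most two \cite{PrR}. Hence $|\Gamma^{\rm ab}|$ is at most twice the order of the abelianization of the profinite group $K\cap SU(V)(\AAA^\infty)$. That order is finite and independent of $\gp$.

This bounds $\rH^1(\cZ_k,P)$ independently of $\gp$ and $N$. The group $\rH^1(\cZ,P)$ injects into it. Indeed, a class vanishing on $\cZ_k$ vanishes on $\overline Z$ by nearby cycles. It then comes from the cohomology of the inertia group, and it is zero because its residues vanish.

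The case $i=0$ bounds the number of connected components of $\cZ_k$. Each balloon meets the smooth ground stratum in a connected set, so the number of irreducible components is bounded too. The residue sequence now bounds $\rH^1(Z_{W[1/p]},\FF_\ell)$.
\end{proof}

\section{Arithmetic level raising theorem for theta functions}\label{S:ALR}

For an automorphic character $\xi$ of the center $U(1)$ that is trivial at infinity, let $\omega(\xi)$ be the $\xi$-isotypic quotient of the finite part of $\omega$. Define $\omega'(\xi)$ in the same way for $V'$. Let $A/M$ be an abelian variety with complex multiplication by $\cO_L$ such that the $\lambda$-part of its first cohomology is $\rho_\mu$. We use two results of Liu \cite{Liu21}, for $n\geq3$.
\begin{enumerate}
\item[(L1)] The space $\varinjlim\Hom_M(\Alb,A)_\QQ$, taken over the compactified Shimura varieties of $U(V')$, has an $L$-rational direct summand whose complexification is $\bigoplus_\xi\omega'(\xi)$ \cite[Theorem 4.18]{Liu21}. Our condition on $e$ is his $\mu$-admissibility.
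\item[(L2)] Each $\omega(\xi)$ is irreducible, and its only realization in the functions on $H(F_0)\backslash H(\AAA^\infty)$ is by theta functions \cite[Appendices B and D]{Liu21}.
\end{enumerate}
By (L2), the space of theta functions is spanned by functions with algebraic values. The same holds for $n=2$ by Step 1 below.

\begin{construction}\label{torsor}
Fix a generator $\delta$ of $\Delta$ and put $\mathsf D=\sum_{i=0}^pi\delta^i$. Let $\alpha:\widetilde Z\to A$ be a morphism over $M$ with $\sum_{g\in\Delta}\alpha\circ g=0$. Then
\[
(\mathsf D\alpha)(\delta x)-(\mathsf D\alpha)(x)=(p+1)\alpha(x).
\]
So $\Delta$ acts on the $A[p+1]$-torsor
\[
\{(x,Q)\in\widetilde Z\times A:(p+1)Q=(\mathsf D\alpha)(x)\}
\]
by $\delta(x,Q)=(\delta x,Q+\alpha(x))$. The torsor therefore descends to $Z$. Let $u(\alpha)\in\rH^1(Z,A[\lambda^\infty])$ be the $\lambda$-primary part of its class. The classes $u(\alpha)$ form an $\cO_\lambda$-module $\cU_\gp$.
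\end{construction}

\begin{lemma}\label{ground}
Every $u\in\cU_\gp$ has zero residue along the ground stratum.
\end{lemma}

\begin{proof}
Off the balloons we have $C'\neq C'^\sharp,C'^\flat$. This means that $\tF$ and $\tV$ are bijective from degree one to degree two on $D^\vee/D$. So $\ker\nu$ and $\cA_0[\gp]$ are Raynaud $\FF_{p^2}$-vector space schemes with isomorphic geometric fibers there.

The local ring at a generic point of the ground stratum has uniformizer $p$. By Raynaud's classification \cite{Ray}, its inertia group acts on the two group schemes by the same character. Thus $\widetilde Z\to Z$ is unramified at that point. As $A$ has good reduction, $\alpha$ extends over the discrete valuation rings above it, and so does the $\lambda$-primary torsor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alr}]
Choose an isomorphism $A[\lambda^\infty](-1)\simeq L_\lambda/\cO_\lambda$. The residues along the balloons give a map
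\[
\res:\cU_\gp\to\rH^0(\Sh_H,L_\lambda/\cO_\lambda).
\]
Its image does not depend on the chosen isomorphism. We must show that any given $L_\lambda$-linear combination of theta functions, reduced modulo $\cO_\lambda$, lies in this image once $\ord_\ell(p+1)$ is large.

\emph{Step 1: reduction to $n\geq4$.}
Put $V^+=V\oplus M^2$, and add a superscript $+$ to the corresponding objects. Choose a Schwartz function for $M^2$ whose theta series is nonzero at $1$. Tensoring with it shows that $\theta$ is the restriction of a theta function on $U(V^+)$.

For $K$ small enough, $\cA\mapsto\cA\times\cA_0^2$ defines a map $\cZ\to\cZ^+$. It pulls $\widetilde Z^+$ back to $\widetilde Z$, and hence $\cU^+_\gp$ into $\cU_\gp$. It sends the generic point of $\PP_z$ to a point of the corresponding balloon at which $\cZ^+$ is smooth. So it commutes with $\res$, and we may assume $n\geq4$. By linearity we may also assume $\theta\in\omega(\xi_0)^K$ for one character $\xi_0$, with values in $L$.

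\emph{Step 2: a large finite module.}
Consider the automorphic characters of $U(1)$ that are trivial at infinity, tame at $\gp$, and trivial on the maximal compact subgroups elsewhere. They are the characters of a finite group, and $\Delta$ maps to this group with bounded kernel and cokernel. Choose such a character $\chi$ of order $\ell^a$ whose restriction to $\Delta$ has order $\ell^b$, with $a-b$ and $\ord_\ell(p+1)-b$ bounded.

By (L1), the $\omega'(\xi_0\chi^i)$ with $\chi^i|_\Delta\neq1$ cut out a saturated $\cO_L$-submodule of $\Hom_M(\Alb\widetilde Z,A)$. Let $\cL$ be its $\lambda$-adic completion. We claim that, with at most $\ell^{a-b}$ exceptions, each of these $\omega'(\xi_0\chi^i)$ contributes to $\cL$.
\begin{itemize}
\item At a nonsplit place other than $\gp$, the local component does not depend on $i$.
\item At a split place, it is induced from a character of the Levi subgroup $\GL_{n-1}\times\GL_1$. Changing $i$ twists this character by an unramified one, so the dimension of the fixed vectors is unchanged.
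\item At $\gp$, the vectors fixed by the lattice $\Lambda'$ in the Heisenberg group form the $p$-dimensional Weil representation of $U(\Lambda'^\vee/\Lambda')$. They are fixed by the level subgroup of $\widetilde Z$, and they contain all characters of $\Delta$ but one.
\end{itemize}
This proves the claim.

Choose a central element $\gamma$ on which $\chi$ has order $\ell^a$, and let $\gamma'=\xi_0(\gamma)^{-1}\gamma$ act on $\cL$. Then $\delta$ acts as a power of $\gamma'$, and $\delta-1$ is injective. Put
\[
\cQ=\ker\bigl(\gamma'-1\mid\cL/(\delta-1)\cL\bigr).
\]
This module is stable under the Hecke operators away from $p$, and the center acts on it by $\xi_0$. Its order is that of $\cL/(\gamma'-1)\cL$. The product of $\zeta-1$ over the $\zeta$ with $\zeta^{\ell^a}=1\neq\zeta^{\ell^{a-b}}$ is $\pm\ell^b$. So the claim gives
\[
\ord_\ell\det(\gamma'-1)\geq b-\ell^{a-b}.
\]
Hence $|\cQ|\to\infty$ as $\ord_\ell(p+1)\to\infty$.

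Moreover, $\cQ$ has a bounded number of generators. Indeed, $\mathsf D$ identifies $\cL/(\delta-1)\cL$ with $(\cL/(p+1)\cL)^\Delta$. Since $\cL$ is saturated, we get injections
\[
\cQ[\ell]\hookrightarrow(\cL/\ell\cL)^\Delta\hookrightarrow\rH^1\bigl(\overline{\widetilde Z},A[\ell]\bigr)^{\Delta\times I},
\]
where $I$ is the inertia group at $\gp$. The Hochschild--Serre sequence bounds the last group in terms of $\rH^1(Z_{W[1/p]},A[\ell])$ and $\rH^2(\Delta\times I,\rH^0(\overline{\widetilde Z},A[\ell]))$. The first is bounded by Theorem~\ref{bounded}, and the second because the number of components is fixed. Therefore the \emph{exponent} of $\cQ$ tends to infinity.

\emph{Step 3: the Hecke action.}
Let $h$ be a fixed Hecke operator of level $K$ with coefficients in $\cO_L$. Let $P_h$ be its characteristic polynomial on $\omega(\xi_0)^K$. We claim that there are $c_h\neq0$ and $m_h$, independent of $\gp$, such that for almost all $\gp$,
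\begin{equation}\label{CH}
c_hP_h(h)^{m_h}\cQ=0 .
\end{equation}
By the description of the local components, the characteristic polynomial of $h$ on the $K^\gp$-fixed vectors in the prime-to-$\gp$ part of $\omega'(\xi_0\chi^i)$ is a specialization of one fixed polynomial. Its coefficients are Laurent polynomials in the values of $\chi^i$ at uniformizers of finitely many split places. Take the product of its conjugates over $L$ and clear denominators. The Cayley--Hamilton theorem then gives a relation on $\cL$ between $h$ and certain powers of $\gamma'$. On $\cQ$ we have $\gamma'=1$, and the relation becomes \eqref{CH}.

\emph{Step 4: the residues.}
Fix a split place $v$ at which $K_v$ is hyperspecial, and $g\in SU(V_v)\setminus K_v$. Let $t_0$ be the operator $[K_vgK_v]$ minus its degree. Its eigenvalue on $\omega(\xi_0)$ is nonzero, because the local component at $v$ is unitary and infinite-dimensional. The zero-cycle $t_0[x]$ has degree zero on every component. So $x\mapsto t_0[x]$ is a morphism $\widetilde Z\to\Alb\widetilde Z$, equivariant for $\Delta$ and the Hecke operators.

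The norm of $\Delta$ kills $\cL$. Composing with this morphism and applying Construction~\ref{torsor} gives an $\cO_\lambda$-linear map $\cL\to\cU_\gp$. It factors through $\cL/(\delta-1)\cL$, since $\delta$ acts trivially on $Z$. We obtain a Hecke equivariant map $u:\cQ\to\cU_\gp$. The pullback of $u(\beta)$ to $\overline{\widetilde Z}$ is the class of $t_0\mathsf D\beta\in\cL/(p+1)\cL$.

Suppose $\res u(\beta)=0$. By Lemma~\ref{ground}, $u(\beta)$ extends to $\cZ$. Theorem~\ref{bounded} then shows that $t_0\beta$ has bounded order. By \eqref{CH} for $t_0$, so does $\beta$. Hence the exponent of $R_\gp=\res u(\cQ)$ tends to infinity with $\ord_\ell(p+1)$.

\emph{Step 5: passage to the limit.}
Take any sequence of good primes with $\ord_\ell(p+1)\to\infty$. After passing to a subsequence, each $R_\gp[\lambda^N]$ is eventually constant. Let $R_\infty$ be the union of the limiting groups. It is an infinite submodule of $\rH^0(\Sh_H,L_\lambda/\cO_\lambda)$, stable under the whole Hecke algebra. Its divisible part is the image of a nonzero Hecke stable subspace $U\subseteq\rH^0(\Sh_H,L_\lambda)$.

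Choose $h$ to be zero on $\omega(\xi_0)^K$ and invertible on all other isotypic components. Then \eqref{CH} shows that $U$ is $\omega(\xi_0)$-isotypic. By (L2), $U$ is the whole space $\omega(\xi_0)^K$ of theta functions. So any given element of its image in $\rH^0(\Sh_H,L_\lambda/\cO_\lambda)$ lies in $R_\gp$ for almost all members of the subsequence. As the sequence was arbitrary, the theorem follows.
\end{proof}

\section{The reciprocity law}\label{S:rec}

Put $\mathbf D=T\otimes_{\cO_\lambda}A[\lambda^\infty]$. For $u\in\cU_\gp$, the class $\iota_{j*}q_j^*u$ lies in $\rH^{2n-1}(X,A[\lambda^\infty](n-1))$. We define
\[
\kappa_j(u)=\pr(\iota_{j*}q_j^*u)\in\rH^1(M,\mathbf D).
\]
For a place $v$ of $M$ not above $S$, let $\partial_v\kappa_j(u)\in\mathbf D(-1)^{\Frob_v}$ be its restriction to inertia. Up to sign, it is the image under $\pr$ of the boundary \eqref{boundary}.

\begin{lemma}\label{balloon}
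Let $z\in\Sh_H$, and write $z$ also for its image in $\Sh_G$. The map $\iota_j$ sends $q_j^{-1}(\PP_z)_{\rm red}$ to $\rY_{j,z}$. A general point of $\rY_{j,z}$ has exactly one preimage, and $q_j$ is \'etale at that preimage.
\end{lemma}

\begin{proof}
On $\PP_z$ the lattices $B_1=(D^\vee)_1$ and $B_2=D_2$ are constant, and they form the module $B$ of \S\ref{ss:cycles}. The polarization pairs $\bar B_1$ perfectly with $\bar B_2$. A point of $\PP_z$ is a line $\mathsf l\subseteq\bar B_2$, and then
\[
D^\vee/B=0\oplus\mathsf l,\qquad p^{-1}D/B=\mathsf l^\perp\oplus\bar B_2 .
\]
The module of $\cG''$ lies between these two. So a point of $q_j^{-1}(\PP_z)$ is a triple $(\mathsf l,U_1,U_2)$, where $(U_1,U_2)$ satisfies \eqref{Yj} and
\[
\mathsf l\subseteq U_2\cap U_1^\perp .
\]
This proves the first assertion.

The space $U_2\cap U_1^\perp$ is always nonzero. Consider the open subset of $\rY_{j,z}$ where it is a line $\mathsf l$ with $\langle\tF^{-1}\mathsf l,\mathsf l\rangle\neq0$. To see that this subset is nonempty, take an orthogonal basis $x_1,\dots,x_n$ of $\varsigma$-fixed vectors in $\bar B_1$. Put $U_1=\langle x_1,\dots,x_{j-1}\rangle$ and $U_2=\langle\tF x_1,\dots,\tF x_j\rangle$, so that $\mathsf l=\langle\tF x_j\rangle$. The subset is dense because $\rY_{j,z}$ is irreducible, and each of its points has exactly one preimage.

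Consider such a preimage. The isogeny $\cG^\vee\to\cG$ is an isomorphism on the line $\omega_1$ exactly when $\tF^{-1}\mathsf l\not\subseteq\mathsf l^\perp$. It is an isomorphism on the line $\Lie_2$ exactly when $\tV^{-1}\mathsf l\not\subseteq\mathsf l^\perp$. These conditions are equivalent by the adjointness of $\tF$ and $\tV$, so both hold. Each of the two isogenies through $\cG''$ is then an isomorphism on both lines.

Now deform $\cG^\vee\to\cG$ over a square-zero thickening. Exactly one lift of the Hodge filtration of $\cG''$ is compatible with the two isogenies. In degree one it is the image of the filtration of $\cG^\vee$, and in degree two it is the preimage of the filtration of $\cG$. By Grothendieck--Messing theory, $q_j$ is \'etale at this point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rec}]
Apply \eqref{boundary} to the normalization of the closure of the generic fiber in $\cZ_j$. By Lemma~\ref{ground} and purity, $u$ extends over the complement of the balloons in $\cZ$. So a component $D$ can have nonzero residue only if $q_j(D)\subseteq\PP_z$ for some $z$. In that case $\iota_{j*}[D]=0$ unless $D$ dominates $\rY_{j,z}$.

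By Lemma~\ref{balloon}, exactly one component over $\PP_z$ does so. The map $q_j$ is \'etale at its generic point, so its residue is $\res_{\PP_z}(u)$. Its map to $\rY_{j,z}$ is generically bijective, so the degree is a power $p^{a_j}$. This degree is computed in the Rapoport--Zink space and is independent of $z$. Hence
\[
\partial(\iota_{j*}q_j^*u)=p^{a_j}\sum_z\res_{\PP_z}(u)\,[\rY_{j,z}].
\]
Applying $\pr$ and using \eqref{pry} gives the theorem.
\end{proof}

\begin{lemma}\label{unram}
The class $\kappa_j(u)$ is unramified at every place $v\neq\gp$ not above $S$.
\end{lemma}

\begin{proof}
Apply \eqref{boundary} to the normalization in $Z_j$ of the smooth model of $X$ at $v$. At the generic points of its special fiber, $\cA$ has good reduction. The local system $\Hom_{\cO_M}(T_\gp\cA_0,T_\gp\cA)$ is unramified at these points. This is clear if $v\nmid p$. If $v\mid p$, it holds because $\cA[\gp^\infty]$ then has banal signature, and so is pro-\'etale locally isomorphic to $\cA_0[\gp^\infty]^n$. Thus the pullback of $\widetilde Z$ is unramified, and all residues of $q_j^*u$ vanish as in Lemma~\ref{ground}.
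\end{proof}

\section{Local conditions above $\ell$}\label{S:ell}

The classes $\kappa_j(u)$ are torsion, and $Z$ changes with $\gp$. We therefore need an estimate that is insensitive to the singularities of integral models.

Let $M'/\QQ_\ell$ be finite and let $\cT$ be a proper flat $\cO_{M'}$-scheme. Write $\rH^i_{\rm syn}(\cT,\ZZ_\ell(r))$ for the syntomic cohomology of its $\ell$-adic completion. It has a multiplicative map to the \'etale cohomology of $\cT_\eta$, and in weight one it is the flat cohomology of the roots of unity \cite[\S\S7--8]{BL}.

\begin{lemma}\label{top}
If $\cT$ has relative dimension $d$, then $\rH^{2d+2}_{\rm syn}(\cT,\ZZ/\ell^N(d+1))=0$.
\end{lemma}

\begin{proof}
We may take $N=1$. Regard $\FF_\ell(d+1)$ as a complex of Nisnevich sheaves on the special fiber. Its stalks are its values on henselian local rings. By rigidity \cite[Theorem 5.2]{AMMN}, the fiber of the map from such a stalk to the value on the residue field lies in degrees at most $d+1$. The value on the residue field is the shifted cohomology of $\Omega^{d+1}_{\log}$. This is zero, because the field has transcendence degree at most $d$ over $\FF_\ell$. So the stalks lie in degrees at most $d+1$. The Nisnevich cohomological dimension is at most $d$, and the lemma follows.
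\end{proof}

Suppose that $\cT_\eta$ is smooth and $r\geq1$. The Poincar\'e lemma and the fundamental exact sequence
\[
0\to\QQ_\ell(r)\to(\mathbb B_{\rm cris}^+)^{\varphi=\ell^r}\to\mathbb B_{\rm dR}^+/\mathrm{Fil}^r\to0
\]
of pro-\'etale sheaves give a functorial map of complexes
\[
\exp:R\Gamma(\cT_\eta,\Omega^{<r})[-1]\to R\Gamma(\cT_\eta,\QQ_\ell(r)).
\]
By the comparison theorems of \cite{Sch}, it induces the Bloch--Kato exponential
\[
\rH^i_{\rm dR}(\cT_\eta)/\mathrm{Fil}^r\to\rH^1\bigl(M',\rH^i(\overline{\cT_\eta},\QQ_\ell(r))\bigr).
\]

\begin{lemma}\label{exp}
The map $\exp$ factors through $R\Gamma_{\rm syn}(\cT,\ZZ_\ell(r))[1/\ell]$.
\end{lemma}

\begin{proof}
For an $\ell$-complete, $\ell$-torsion-free ring $R$, the Beilinson fiber square identifies the fiber of $\ZZ_\ell(r)(R)\to\ZZ_\ell(r)(R/\ell)$ with $(L\Omega_R/\mathrm{Fil}^r)[-1]$, up to a natural isogeny. This is \cite[Theorem 6.17]{AMMN}, extended from quasisyntomic rings by left Kan extension. After inverting $\ell$ and gluing, it gives a map from $R\Gamma(\cT_\eta,\Omega^{<r})[-1]$ to rational syntomic cohomology.

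The composite with the \'etale realization is natural in $R$, so it can be computed on perfectoid covers of the generic fiber. There the fiber sequence is the fundamental exact sequence, up to a nonzero scalar \cite[\S\S6--7]{AMMN}. The map from derived de Rham cohomology to $\mathbb B^+_{\rm dR}$ is the one given by the Poincar\'e lemma \cite{GL}. So the composite is a nonzero multiple of $\exp$.
\end{proof}

Assume Hypothesis~\ref{hyp}(1), and let $\mathbf T=\Hom(\mathbf D,\QQ_\ell/\ZZ_\ell(1))$. By Proposition~\ref{galois}, this is a lattice in $\bV$. The representation $\bV$ is pure of weight $-1$ at every finite place \cite{Car}. Hence its local $\rH^1_f$ is zero away from $\ell$, and equals the image of the exponential above $\ell$.

\begin{proposition}\label{atell}
Let $v\mid\ell$, and let $s\in\rH^1(M_v,\mathbf T)$ have image in $\rH^1_f(M_v,\bV)$. There is an integer $c\neq0$ such that $c\langle s,\kappa_j(u)\rangle_v=0$ for all good $\gp$, all $j$ and all $u\in\cU_\gp$.
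\end{proposition}

\begin{proof}
We may restrict to a fixed finite extension $M'$ of $M_v$ over which the moduli interpretation applies and $A$ and $\cA_0$ have good reduction. Put $d=n-1+\dim A$. Then $\bV$ is a direct summand of $\rH^{2d-1}_c(\overline X\times\overline{A^\vee},\QQ_\ell(d))$.

Fix a smooth compactification $X^c$ of $X$ with strict normal crossings boundary, and a proper flat model of $X^c$. Applying $\exp$ to $X^c\times A^\vee$ and to its closed boundary strata gives a version of $\exp$ with compact supports. Since $s$ is an exponential, it lifts to a class
\[
\hat s\in\rH^{2d}_c\bigl((X\times A^\vee)_{M'},\QQ_\ell(d)\bigr)
\]
in the image of this map. After multiplying by a constant, $\hat s$ is integral. By Lemma~\ref{exp}, we may also assume that its image on $X^c\times A^\vee$ comes from integral syntomic cohomology.

Let $\wp\in\rH^1(A^\vee,T_\ell A^\vee)$ be the class of the tower of multiplication maps. Let
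\[
\tilde s\in\rH_c^{2n-1}(X_{M'},T_\ell A^\vee(n-1))
\]
be the pushforward of $\hat s\cup\wp$. The $\pi$-part of the geometric cohomology lies in a single degree. So there is a Hecke operator $t$, supported in $S$, whose transpose sends $\tilde s$ to a nonzero multiple of $\pr^\vee(s)$. None of these choices involves $\gp$.

It remains to show that $\tilde s$ pairs to zero with $t\,\iota_{j*}q_j^*u$. This class is a sum of terms $f_*q^*u'$, with $u'\in\cU_\gp$, $q:Z'\to Z$ finite \'etale and $f:Z'\to X$ finite. Regard $u'=u(\alpha)$ as an $A[\ell^N]$-torsor. The pairing with $f_*q^*u'$ is, up to sign, the trace of
\begin{equation}\label{cup}
(f\times1)^*\hat s\cup(q^*u'\cup\wp)\in\rH_c^{2d+2}\bigl((Z'\times A^\vee)_{M'},\ZZ/\ell^N(d+1)\bigr).
\end{equation}

Choose a proper normal model of $Z_{M'}$ over which $\cA$ extends to a semi-abelian scheme \cite{Lan}. The local monodromy on $\cA[\gp]$ is unipotent. It is therefore trivial on $\ker\nu$, which has rank one over $\FF_{p^2}$. So $\widetilde Z$ extends to an \'etale $\Delta$-torsor over this model. Replace that torsor by the closure of the graph of $(\alpha\circ g)_{g\in\Delta}$, on which $\Delta$ still acts freely. Construction~\ref{torsor} now extends $u'$ to a flat $A[\ell^N]$-torsor on a proper model of $Z_{M'}$.

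Take a proper flat model of $Z'_{M'}$ that maps to this model and to the model of $X^c$. Let $\cT$ be its product with the abelian scheme extending $A^\vee$. By the Weil pairing, $q^*u'\cup\wp$ extends to $\rH^2_{\rm syn}(\cT,\ZZ/\ell^N(1))$. The image of \eqref{cup} on $\cT_\eta$ thus comes from $\rH^{2d+2}_{\rm syn}(\cT,\ZZ/\ell^N(d+1))$, which vanishes by Lemma~\ref{top}. The trace factors through that image, so it is zero.
\end{proof}

\section{Vanishing of the Selmer group}\label{S:Sel}

\begin{proof}[Proof of Theorem~\ref{main}]
We may enlarge $L$ and assume that $\phi$ and $\theta$ have values in $\cO_L$. Then
\[
\cP_0=\sum_{z\in\Sh_H}\phi(z)\theta(z)\neq0 .
\]
Suppose that $\rH^1_f(M,\bV)$ contains a nonzero class. Represent a multiple of it by a cocycle $s$ with values in $\mathbf T$, unramified outside $S$. After multiplying again, $s$ is locally trivial at the places above $S\setminus\{\ell\}$. By Proposition~\ref{atell}, we may also assume that it pairs to zero with every $\kappa_j(u)$ at the places above $\ell$. The global reciprocity law and Lemma~\ref{unram} then give
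\begin{equation}\label{zero}
\langle s(\Frob_{\gp\cO_M}),\partial_\gp\kappa_j(u)\rangle=0
\end{equation}
for every good $\gp$, every $j$ and every $u\in\cU_\gp$.

Let $\sigma$ be as in Hypothesis~\ref{hyp}(2). We claim that
\begin{equation}\label{claim}
s(\sigma^2)\in(\sigma^2-1)\bV\neq\bV .
\end{equation}
By the Chebotarev theorem, there is a sequence of good primes, with places of $\overline M$ above them, whose Frobenius elements converge to $\sigma$ in the Galois group unramified outside $S$. Along this sequence $p\to-1$ in $\ZZ_\ell$. After passing to a subsequence, each $y_j$ converges in $T$ to a vector $y_{j,\infty}$. The vectors $y_j^*$ stay in a fixed lattice, and \eqref{det} has a nonzero limit because $\rho(\sigma^2)$ has distinct eigenvalues. Hence the $y_{j,\infty}$ are linearly independent.

Fix $N$. By Theorems~\ref{alr} and~\ref{rec}, far enough along the sequence there is $u\in\cU_\gp$ with
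\[
\partial_\gp\kappa_j(u)=\cP_0\,y_j\otimes a_j ,
\]
where $a_j$ generates $A[\lambda^N](-1)$. Since $\mu_\gp(p)=-1$, Frobenius acts on $T_\lambda A(-1)$ by $-1/p$, which tends to $1$. The singular part is Frobenius invariant. Letting $N$ grow and using $\cP_0\neq0$, we find that $\sigma^2$ fixes every $y_{j,\infty}$. In the same way, \eqref{zero} shows that $s(\sigma^2)$ is orthogonal to every $y_{j,\infty}$.

On $\Gamma_E$, conjugate self-duality gives $\sW\simeq\rho\otimes(\rho^\sigma)^\vee$. So $\sigma^2$ acts on $\sW$ as conjugation by $\rho(\sigma^2)$, and its invariants on $\sW^\vee$ have dimension exactly $n$. They are therefore spanned by the $y_{j,\infty}$. As $\sigma^2$ acts trivially on $\rho_\mu(1)$, this proves \eqref{claim}.

Let $\Gamma^\circ\subseteq\Gamma_{F_0}$ be the common kernel of $\Ind\rho$, $\Ind\rho_\mu$ and the cyclotomic character. The group $\Gamma_M/\Gamma^\circ$ has reductive Lie algebra. This Lie algebra acts semisimply on $\bV$ without invariants, so $\rH^1(\Gamma_M/\Gamma^\circ,\bV)=0$. Thus $s|_{\Gamma^\circ}$ is a nonzero equivariant homomorphism.

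For $h\in\Gamma^\circ$, the element $h\sigma$ also satisfies Hypothesis~\ref{hyp}(2), and
\[
s((h\sigma)^2)=s(h)+s(\sigma h\sigma^{-1})+s(\sigma^2).
\]
By \eqref{claim}, every sum $s(h)+s(\sigma h\sigma^{-1})$ lies in the proper subspace $(\sigma^2-1)\bV$.

The pairs $(s(h),s(\sigma h\sigma^{-1}))$ span a subrepresentation of $\bV\oplus\bV^\sigma$ with both projections nonzero. The two summands are irreducible. They are not isomorphic, because the Hodge--Tate weights of $\sW$ sum to zero while those of $\rho_\mu$ and $\rho_\mu^\sigma$ differ. So the pairs span $\bV\oplus\bV^\sigma$, and the sums span $\bV$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
In both cases the Zariski closure of the image of $(\rho,\rho^\tau)$ contains an element $(g,1)$ with $g$ regular unipotent. In case (1) it comes from the monodromy operator at $w$, by local-global compatibility \cite{Car}, also when $w\mid\ell$. In case (2) it comes from the theorems of Serre and Faltings together with Goursat's lemma.

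Let $\mathbf G_1\times1$ be the connected semisimple normal subgroup generated by this element. It acts irreducibly on $\rho$, since $g$ has a single Jordan block. By symmetry there is a similar subgroup in the second factor. This proves Hypothesis~\ref{hyp}(1).

Since $E\not\subseteq M(\zeta_{\ell^\infty})$, there is $\sigma_0\in\Gamma_{E_0}\setminus\Gamma_E$ with cyclotomic character $-1$. As $h$ runs over $\Gamma_{E(\zeta_{\ell^\infty})}$, the Zariski closure of the elements $\rho((h\sigma_0)^2)$ contains the coset $\mathbf G_1\rho(\sigma_0^2)$. Some element of this coset fixes a pinning of $\mathbf G_1$, and so commutes with a principal $\mathrm{SL}_2$. That subgroup acts irreducibly, so the element is scalar. Multiplying it by a general element of $\mathrm{SL}_2$ gives a matrix with distinct eigenvalues. This is an open condition, so some $h\sigma_0$ satisfies Hypothesis~\ref{hyp}(2).
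\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
The assumed prediction gives a skew-hermitian space and a descent $\pi$ of $\Pi$ with nonzero period. Every real place of $F_0$ splits in $F$, so the local functional there is an ordinary Fourier--Jacobi functional. Exactly one member of the archimedean Vogan packet carries such a functional \cite{Xue}. For the definite space of the appropriate sign, the trivial representation does, since the Gaussian is invariant. So the space is $V\otimes e$ with $V$ totally positive definite and $e$ as above, and $\pi$ is trivial at infinity. We may then take the archimedean Schwartz function to be the Gaussian, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
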